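\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{con}{Assumption}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathcal V}
\newcommand{\Cl}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{\Large\bf The Batchelor scale for passive scalars in stochastic Navier-Stokes flows with jumps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\begin{abstract}
We consider a scalar with diffusivity $\kappa$, transported by the 2D stochastic Navier-Stokes equations (SNSEs) on the torus. The driving L\'evy noise acts on all Fourier modes and may be Gaussian or of pure jump type.
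First, we prove that the almost sure exponential decay rate of the scalar is at most a constant independent of $\kappa$. This settles the Batchelor scale conjecture of Miles and Doering for these flows. The best earlier bound, for Gaussian noise, was a negative power of $\kappa$.
Second, we prove that the rate is bounded away from zero, so that the scalar lives on the length scale $\sqrt\kappa$ in a mean square sense.
Both results rest on a Girsanov-type construction which changes the velocity during a short time window and leaves its future untouched. They also hold for the 3D hyperviscous equations.

\medskip\noindent
{\bf Keywords:} stochastic Navier-Stokes equations, L\'evy processes, passive scalar, Batchelor scale, Lyapunov exponent, Girsanov Theorem.
\end{abstract}

\section{Introduction}

Brze\'zniak, Peng and Zhai \cite{BPZ} developed the well-posedness and large deviation theory of the 2D SNSEs with jumps on bounded time intervals. A central tool there is a change of measure which turns a perturbation of the noise into a control. The existence of a unique statistical equilibrium is known for many Gaussian and jump noises; see \cite{KS,PZZ} and the references therein. In this paper we use a change of measure to answer a long-time question of a quantitative kind: how fast does such a flow homogenise a substance that it carries?

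The concentration $\rho$ of the substance has mean zero and solves
\begin{equation}\label{AD}
\partial_t\rho+u\cdot\nabla\rho=\kappa\Delta\rho .
\end{equation}
Batchelor \cite{Ba} predicted that stretching and diffusion balance at the length $\sqrt\kappa$. Since
\[
\frac{d}{dt}\log\|\rho_t\|_{L^2}=-\kappa\,\frac{\|\nabla\rho_t\|_{L^2}^2}{\|\rho_t\|_{L^2}^2},
\]
this amounts to exponential decay at a rate which tends neither to $0$ nor to $\infty$ as $\kappa\to0$. Miles and Doering \cite{MD} put forward the conjecture that filaments do not become thinner than Batchelor's length. For general Lipschitz flows, the available lower bound on $\|\rho_t\|_{L^2}$ is doubly exponential in time \cite{Poon,MD}. Specially designed flows do produce superexponential decay \cite{Ro}.

For random flows, the following is known.
\begin{enumerate}
\item[(i)] Bedrossian, Blumenthal and Punshon-Smith \cite{BBPS1} proved that the rate is bounded away from zero for the SNSEs with non-degenerate Gaussian noise. See \cite{BBPS2} for the spectrum of a forced scalar.
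\item[(ii)] For velocities which are white in time, that side is due to Gess and Yaroslavtsev \cite{GY}. The opposite side was proved for a four-mode white-in-time model by Chemnitz and Chemnitz \cite{CC}.
\item[(iii)] For the SNSEs with Gaussian noise, Hairer, Punshon-Smith, Rosati and Yi \cite{HPRY}, building on \cite{HR}, proved that the rate is finite and at most a negative power of $\kappa$.
\item[(iv)] Punshon-Smith and Rosati \cite{PR} showed that in the same setting the rate does not depend on the initial data; see also \cite{LLL} for the linearised equation. The bound uniform in $\kappa$ is recorded in \cite{PR} as an open problem.
\end{enumerate}

Our first and main goal is to prove this uniform bound. The idea is as follows. Forcing at frequency $\Lambda$ moves a fraction $\Lambda^{-C}$ of the scalar from frequency $\Lambda$ to the lowest modes. This mechanism is already used in \cite{HR,HPRY}, and here $\Lambda$ is a power of $1/\kappa$. Diffusion cannot damp the lowest modes before a time of order $\log(1/\kappa)$. A loss $\kappa^C$ once in every such period gives a bounded rate.

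The obstacle is that the transferred part is tiny, and the rest of the scalar might cancel it later. We therefore do not follow the scalar forward in time. We pair it with a solution of the backward equation, which depends on the future of the velocity. We then perturb the noise so that this future stays \emph{exactly} the same. The pairing becomes an almost affine function of the size of the perturbation, and hence it is rarely small.

Our second goal is to extend (i) to jump noise. We need only polynomial moments of the velocity. As in \cite{DKK,BBPS1}, we work with the two-point motion. The new point is to condition on the velocity at discrete times. The evolution then factorises into $L^2$ contractions, a positive fraction of which are strict. The gap comes from a Hardy-type inequality, in the spirit of the treatment of white-in-time flows in \cite{CDG}.

Our third goal is the construction behind both results, Proposition \ref{prop-G}. Feedback on low modes combined with the Girsanov Theorem is a classical device \cite{Ha,Ma,KS}. Conditioning on a subordinator in order to use Gaussian tools is borrowed from \cite{Zh,PZZ}. What we need in addition is an exact return to the original trajectory, at a cost which is polynomial in all the parameters.

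Section \ref{sec-SNSE} fixes the setting. Section \ref{sec-main} states Theorem \ref{thm-main} and reduces it to two claims. The Girsanov-type construction occupies Section \ref{sec-G}, and the two claims are verified in Sections \ref{sec-C1} and \ref{sec-C2}. Moment estimates and a Poincar\'e-type inequality are proved in the appendices.

\section{The SNSEs and the passive scalar}\label{sec-SNSE}

Let $\T^d=(\R/2\pi\mathbb Z)^d$, with normalised Lebesgue measure. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and scalar product of $L^2$, and $\|v\|_s=\|(-\Delta)^{s/2}v\|$. Let $H^s$ be the corresponding space of divergence-free vector fields with mean zero, and let $\Pi$ be the orthogonal projection onto $H^0$. Let $(e_j)$ be the real Fourier basis of $H^0$, with wave vectors $k_j$, and let $P_N$ be the projection onto the modes with $|k_j|\le N$.

We fix $\nu>0$ and treat two cases together:
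\[
(d,\gamma)=(2,1)\quad\text{(the 2D SNSEs)},\qquad (d,\gamma)=(3,2)\quad\text{(the hyperviscous case)}.
\]
With $A=\nu(-\Delta)^\gamma$ and $B(u,v)=\Pi(u\cdot\nabla v)$, the equation is
\begin{equation}\label{SNS}
du+Au\,dt+B(u,u)\,dt=dL_t,\qquad u_0\in H^5 .
\end{equation}
We will use the standard inequalities, with $0<t\le1$,
\begin{equation}\label{basic}
\|B(u,v)\|_4\le C\|u\|_5\|v\|_5,\qquad \|e^{-tA}v\|_5\le Ct^{-1/2}\|v\|_4,\qquad \|u\|_{C^3}\le C\|u\|_5 .
\end{equation}

\begin{con}\label{con}
We have $L_t=W_{S_t}+Z_t$, where $W,S,Z$ are independent and satisfy the following.
\begin{itemize}
\item[(N1)] $W=\sum_jq_j\beta_je_j$, with independent standard Brownian motions $\beta_j$. Moreover, $\sum_jq_j^2|k_j|^{10}<\infty$, and $q_j\ge q_*|k_j|^{-\alpha}$ for some $q_*,\alpha>0$.
\item[(N2)] $S$ is a subordinator with finite moments of all orders. For some $a\in(0,1)$ and all large $\lambda$, $\E e^{-\lambda S_1}\le e^{-\lambda^a}$.
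\item[(N3)] $Z$ is an $H^5$-valued L\'evy process with finite moments of all orders.
\end{itemize}
\end{con}

\begin{remark}
The choice $S_t=t$, $Z=0$ gives Gaussian noise. If $Z=0$ and $S$ has no drift and L\'evy measure $s^{-3/2}e^{-s}ds$, then $L$ is a pure jump process, that is, an integral against a compensated Poisson random measure. A deterministic force $f\in H^5$ is included by taking $Z_t=tf$.
\end{remark}

Equation \eqref{SNS} is solved in the usual way, by subtracting the stochastic convolution; see \cite[Chapter 2]{KS}. The solution is unique, c\`adl\`ag in $H^5$, and a measurable function of $u_0$ and of the path of $L$. It is a strong Markov process with respect to the filtration $(\mathcal F_t)$ of $L$. The letters $c,C$ denote positive constants which may depend on $d$, $\nu$ and the laws of $W,S,Z$, but never on $\kappa$ or on the initial data.

The next lemma is proved in Appendix \ref{app-A}.

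\begin{lemma}\label{lem-mom}
There is a continuous function $\V$ on $H^5$, with $\V(u)\ge1+\|u\|_5^2$, such that
\begin{equation}\label{mom}
\E\sup_{t\le1}\V(u_t)\le C\V(u_0).
\end{equation}
Moreover, let $X_k=\sup\{\V(u_t):t\ge0,\ |t-k|\le1\}$. There is a constant $C_*$ such that, for every $u_0$,
\begin{equation}\label{LLN}
\limsup_{n\to\infty}\frac1n\sum_{k\le n}X_k^2\le C_*,\qquad\Pp\text{-a.s.}
\end{equation}
\end{lemma}

Let $\kappa\in(0,1]$, and let $\rho$ solve \eqref{AD} with a nonzero initial datum $\rho_0\in L^2(\T^d)$ of mean zero. We introduce the Dirichlet quotient and a clock:
\[
Q_t=\frac{\|\nabla\rho_t\|^2}{\|\rho_t\|^2}\ge1,\qquad \Cl(t)=\int_0^t(1+\|u_s\|_5)\,ds .
\]
The following facts are classical; see \cite{Poon,MD}.

\begin{lemma}\label{lem-Q}
For $t>0$ we have $\rho_t\ne0$ and $Q_t<\infty$. For $0\le s\le t$,
\begin{equation}\label{Q}
\log\frac{\|\rho_s\|}{\|\rho_t\|}=\kappa\int_s^tQ_r\,dr,\qquad Q_t\le Q_s\,e^{C(\Cl(t)-\Cl(s))}.
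\end{equation}
\end{lemma}

\begin{proof}
By parabolic smoothing, $\nabla\rho_t\in L^2$ for $t>0$. As long as $\rho_t\neq0$, the first formula is the energy identity. Since $\|\nabla\rho\|^2\le\|\rho\|\|\Delta\rho\|$, we also have
\[
\dot Q\le2\|\nabla u\|_{L^\infty}Q-2\kappa\frac{\|\Delta\rho\|^2}{\|\rho\|^2}+2\kappa Q^2\le2\|\nabla u\|_{L^\infty}Q .
\]
Thus $Q$ cannot blow up, and by the first formula $\rho$ cannot vanish.
\end{proof}

\section{The Batchelor scale}\label{sec-main}

\subsection{Statement of the main result}

\begin{theorem}\label{thm-main}
Let Assumption \ref{con} hold. There exist constants $0<\lambda_-\le\lambda_+<\infty$ with the following property. For every $\kappa\in(0,1]$, every $u_0\in H^5$ and every nonzero $\rho_0\in L^2(\T^d)$ of mean zero, $\Pp$-a.s.,
\begin{equation}\label{main}
-\lambda_+\le\liminf_{t\to\infty}\frac1t\log\|\rho_t\|\le\limsup_{t\to\infty}\frac1t\log\|\rho_t\|\le-\lambda_- .
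\end{equation}
The same holds with $\|\rho_t\|_{-1}$ in place of $\|\rho_t\|$.
\end{theorem}

\begin{corollary}\label{cor}
In the setting of Theorem \ref{thm-main}, $\Pp$-a.s.,
\[
\frac{\lambda_-}{\kappa}\le\liminf_{t\to\infty}\frac1t\int_0^t\frac{\|\nabla\rho_s\|^2}{\|\rho_s\|^2}\,ds\le\limsup_{t\to\infty}\frac1t\int_0^t\frac{\|\nabla\rho_s\|^2}{\|\rho_s\|^2}\,ds\le\frac{\lambda_+}{\kappa}.
\]
For every $\delta>0$, the filament length $\|\rho_t\|_{-1}/\|\rho_t\|$ of \cite{MD} is at least $\delta\sqrt\kappa$, except on a set of times of upper density at most $\lambda_+\delta^2$.
\end{corollary}

\begin{proof}
The first assertion is \eqref{main} combined with \eqref{Q}. The second follows from the Chebyshev inequality and
\begin{equation}\label{interp}
Q_t^{-1/2}\|\rho_t\|\le\|\rho_t\|_{-1}\le\|\rho_t\|. \qedhere
\end{equation}
\end{proof}

\begin{remark}
Assumption \ref{con} covers the Gaussian power-law noises of \cite{PR}. For these, \cite{PR} shows that $t^{-1}\log\|\rho_t\|$ converges to the top Lyapunov exponent $\lambda_1(\kappa)$ of \eqref{AD}. Hence $-\lambda_+\le\lambda_1(\kappa)\le-\lambda_-$ for all $\kappa\in(0,1]$.
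\end{remark}

\begin{remark}
The lower bound on $q_j$ in (N1) is essential to our proof of the first inequality in \eqref{main}. We do not treat noise with finitely many modes, multiplicative noise, or domains with boundary. Nor do we prove that the rate converges as $\kappa\to0$.
\end{remark}

\subsection{Reduction to two claims}

Let $c_0\in(0,1)$ be a small constant, fixed in Section \ref{sec-C1}, and set
\[
R=c_0\log(e/\kappa).
\]
Define stopping times $\sigma_n$ by $\Cl(\sigma_n)=nR$. They are finite and tend to infinity.

\medskip\noindent
{\bf Claim 1.} {\it There is a constant $C_0$ such that, for all $\kappa\in(0,1]$ and all $\Lambda\ge\max\{\V(u_0),Q_0^{1/2}\}$,}
\[
\Pp\big(\|\rho_{\sigma_1}\|\le\Lambda^{-C_0}\|\rho_0\|\big)\le C_0/\Lambda .
\]

The second claim needs more notation. Given a velocity path $u$ and $\tau>0$, let
\begin{equation}\label{2pt}
d\mathsf X=u(t,\mathsf X)\,dt+\sqrt{2\kappa}\,db,\qquad d\mathsf Y=u(t,\mathsf Y)\,dt+\sqrt{2\kappa}\,db',\qquad(\mathsf X_0,\mathsf Y_0)=(x,y).
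\end{equation}
Here $b,b'$ are independent Brownian motions in $\R^d$, independent of the noise in \eqref{SNS}. Let $\mathbf P[u]F(x,y)$ be the average of $F(\mathsf X_{2\tau},\mathsf Y_{2\tau})$ over $b,b'$. This Markov operator preserves Lebesgue measure. It is therefore a contraction on the space $\mathcal H$ of mean-zero functions in $L^2(\T^d\times\T^d)$. Its adjoint maps $\rho_0\otimes\rho_0$ to $\rho_{2\tau}\otimes\rho_{2\tau}$. For fixed $u_0$, put
\[
K=\E\big[\mathbf P[u]\,\big|\,u_{2\tau}\big].
\]
This is again a contraction on $\mathcal H$, and $\|K\|$ denotes its norm there.

\medskip\noindent
{\bf Claim 2.} {\it For every $M_0\ge1$ there exist $\eps_0>0$ and $\tau>0$, with $1/(2\tau)\in\mathbb N$, such that for all $\kappa\in(0,1]$ and all $u_0$ with $\V(u_0)\le M_0$,}
\[
\Pp\big(\|K\|\le1-\eps_0\big)\ge\eps_0 .
\]

\begin{proof}[Proof of Theorem \ref{thm-main}, assuming the claims]
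We proceed in three steps.

\medskip\noindent
{\bf Step 1. The lower bound.} Set
\[
\ell_n=\log\frac{\|\rho_{\sigma_n}\|}{\|\rho_{\sigma_{n+1}}\|},\qquad\Lambda_n=\max\{\V(u_{\sigma_n}),Q_{\sigma_n}^{1/2}\},\qquad\zeta_n=(\ell_n-C_0\log\Lambda_n)^+ .
\]
These are finite for $n\ge1$ by Lemma \ref{lem-Q}. The strong Markov property and Claim 1 with $\Lambda=e^r\Lambda_n$ give
\[
\Pp(\zeta_n>C_0r\mid\mathcal F_{\sigma_n})\le C_0e^{-r},\qquad r>0 .
\]
By the strong law of large numbers for martingales,
\begin{equation}\label{zeta}
\limsup_{n\to\infty}\frac1n\sum_{j=1}^n\zeta_j\le C,\qquad\Pp\text{-a.s.}
\end{equation}

Next we bound $\Lambda_{n+1}$. By \eqref{Q},
\[
Q_{\sigma_{n+1}}\le\frac{e^{CR}\,\ell_n}{\kappa(\sigma_{n+1}-\sigma_n)} .
\]
Let $k(n)$ be the integer part of $\sigma_n$. Since $\dot\Cl\le2\V(u)$ and $R\ge c_0$, we have $\sigma_{n+1}-\sigma_n\ge c_0/(2X_{k(n+1)})$. Also $\log(1/\kappa)\le R/c_0$. Consequently,
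\[
\log\Lambda_{n+1}\le CR+\log(1+\ell_n)+\log X_{k(n+1)} .
\]
Using $C_0\log(1+\ell)\le\ell/2+C$, we arrive at
\begin{equation}\label{rec}
\ell_{n+1}\le\tfrac12\ell_n+CR+C\log X_{k(n+1)}+\zeta_{n+1}.
\end{equation}

Let $n(t)$ be the largest $n$ with $\sigma_n\le t$. Then
\[
c_0\,n(t)\le R\,n(t)\le\Cl(t)\le2\sum_{k\le t}X_k .
\]
Moreover, $[k,k+1)$ contains at most $CX_k$ of the times $\sigma_n$. Summing \eqref{rec}, we get
\[
\log\frac{\|\rho_0\|}{\|\rho_t\|}\le\sum_{n\le n(t)}\ell_n\le2\ell_0+C\sum_{k\le t}X_k^2+2\sum_{n=1}^{n(t)}\zeta_n .
\]
The first inequality in \eqref{main} now follows from \eqref{LLN} and \eqref{zeta}.

\medskip\noindent
{\bf Step 2. The two norms have the same rate.} For $1\le k\le t<k+1$, \eqref{Q} gives $Q_t\le e^{CX_k}\int_{t-1}^tQ_s\,ds$. The integral is $O(t)$ by Step 1, and $X_k=O(\sqrt k)$ by \eqref{LLN}. Thus $\log Q_t=o(t)$. By \eqref{interp},
\begin{equation}\label{same}
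\log\|\rho_t\|_{-1}=\log\|\rho_t\|+o(t),\qquad\Pp\text{-a.s.}
\end{equation}

\medskip\noindent
{\bf Step 3. The upper bound.} Apply Claim 2 with $M_0=(2C_*)^{1/2}$, and put $t_n=2\tau n$. Let $K_n$ be the conditional expectation, given $u_{t_n}$ and $u_{t_{n+1}}$, of the two-point operator over $[t_n,t_{n+1}]$.

By \eqref{LLN}, the indices $n$ with $\V(u_{t_n})\le M_0$ have lower density at least $1/2$. By Claim 2 and the strong law for martingales, those with $\|K_n\|\le1-\eps_0$ have lower density at least $\eps_0/2$. Hence, almost surely,
\[
\prod_{j<n}\|K_j\|\le e^{-2c_1n}\quad\text{for all large }n,\qquad c_1=\eps_0^2/8 .
\]

Let $\mathcal G=\sigma(u_{t_n}:n\ge0)$. By the Markov property, the pieces of $u$ on the intervals $[t_n,t_{n+1}]$ are independent given $\mathcal G$, and the law of each piece depends only on its endpoints. Therefore
\[
\Gamma_n:=\E[\rho_{t_n}\otimes\rho_{t_n}\mid\mathcal G]=K_{n-1}^*\cdots K_0^*(\rho_0\otimes\rho_0).
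\]
Since $\sum_{k\neq0}|k|^{-4}<\infty$ for $d\le3$, the Cauchy-Schwarz inequality in Fourier space yields
\[
\E\big[\|\rho_{t_n}\|_{-1}^2\mid\mathcal G\big]\le C\|\Gamma_n\|\le C\|\rho_0\|^2\prod_{j<n}\|K_j\| .
\]
So the series $\sum_ne^{c_1n}\|\rho_{t_n}\|_{-1}^2$ has a finite conditional expectation, and converges almost surely. By \eqref{same} and the monotonicity of $\|\rho_t\|$, the last inequality in \eqref{main} holds with $\lambda_-=c_1/(4\tau)$. This finishes the proof of Theorem \ref{thm-main}.
\end{proof}

\section{A Girsanov-type construction}\label{sec-G}

The result of this section concerns the velocity alone. It adds a prescribed field $g$ to the velocity during $[0,\tau]$, up to a small error, and changes nothing after time $2\tau$.

\begin{proposition}\label{prop-G}
There exist $c_*,\beta>0$ such that the following holds. Let $M,N\ge1$ and $\tau\in(0,\frac12]$. Let $0<h\le c_*(M+N)^{-6}$ be such that $\tau/h\ge2$ is an integer. For each $u_0\in H^5$ there exist an event $\mathcal E$, and processes $u^g=u+w^g$ starting from $u_0$ and indexed by $g\in P_NH^5$ with $\|g\|_5<N$, with these properties.
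\begin{itemize}
\item[(G1)] On $\mathcal E$ we have $\sup_{t\le2\tau}\|u_t\|_5\le M$. Moreover, $\Pp(\mathcal E^c)\le h+\Pp(\sup_{t\le1}\|u_t\|_5>M)$.
\item[(G2)] On $\mathcal E$ we have $w^g_t=0$ for $t\ge2\tau$, $\ \sup_t\|w^g_t\|_5\le C\|g\|_5$, and
\[
\int_0^{2\tau}\|w^g_t-\one_{[0,\tau]}(t)g\|_5\,dt\le Ch^{1/4}\|g\|_5 .
\]
\item[(G3)] On $\mathcal E$ the map $g\mapsto w^g\in L^1(0,2\tau;H^5)$ is smooth. For $\|g\|_5\le N/2$, its derivative in the direction $g'$ satisfies
\[
\int_0^{2\tau}\|\partial_{g'}w^g_t-\one_{[0,\tau]}(t)g'\|_5\,dt\le Ch^{1/4}\|g'\|_5 .
\]
\item[(G4)] Put $\mathfrak c=h^{-\beta}\|g\|_5^2$. For every measurable $[0,1]$-valued functional $\Phi$ of the velocity path,
\[
|\E\Phi(u^g)-\E\Phi(u)|\le(e^{\mathfrak c}-1)^{1/2},\qquad\E\Phi(u^g)\le e^{\mathfrak c/2}\big(\E\Phi(u)\big)^{1/2}.
\]
\end{itemize}
\end{proposition}

\begin{proof}
We use four steps. The constant $c_*$ is decreased whenever necessary.

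\medskip\noindent
{\bf Step 1. The grid.} Let $n=\tau/h$. Define step lengths $h_j$ and targets $g_j$ by
\[
h_j=h,\quad g_j=g\qquad(0\le j<n),\qquad\qquad h_{n+i}=\frac h{(i+1)^2},\quad g_{n+i}=0\qquad(i\ge0).
\]
Put $s_j=h_0+\dots+h_{j-1}$, so that $s_n=\tau$ and $s_\infty<2\tau$. Let $\Delta_j=S_{s_{j+1}}-S_{s_j}$. By (N2) with $\lambda=h_j^{-2/a}$,
\[
\Pp(\Delta_j<h_j^{2/a})\le e\,\E e^{-\lambda\Delta_j}\le e^{1-1/h_j}.
\]
These probabilities sum to at most $h$. Hence (G1) holds for
\[
\mathcal E=\Big\{\sup_{t\le2\tau}\|u_t\|_5\le M\Big\}\cap\big\{\Delta_j\ge h_j^{2/a}\text{ for all }j\big\}.
\]

\medskip\noindent
{\bf Step 2. The control.} Call step $j$ \emph{active} if $\sup_{t\le s_j}\|u_t\|_5\le M$ and $\Delta_i\ge h_i^{2/a}$ for all $i\le j$. We define $u^g$ recursively as the solution of \eqref{SNS} with an additional force. On an active step $(s_j,s_{j+1}]$ this force is
\begin{equation}\label{force}
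e^{-(t-s_j)A}v_j\,\frac{dS_t}{\Delta_j},\qquad v_j=P_{1/h_j}(g_j-w_j),\qquad w_j=w^g_{s_j}.
\end{equation}
At all other times it is zero. On an active step, $w=w^g$ satisfies
\begin{equation}\label{mild}
w_t=e^{-(t-s_j)A}\Big(w_j+\frac{S_t-S_{s_j}}{\Delta_j}\,v_j\Big)-\int_{s_j}^te^{-(t-r)A}\big(B(u,w)+B(w,u)+B(w,w)\big)\,dr .
\end{equation}

\medskip\noindent
{\bf Step 3. Pathwise estimates.} Suppose that step $j$ is active, that $\|u\|_5\le M$ on it, and that $\|w_j\|_5\le2\|g\|_5$. Write $m_j=\|w_j\|_5+\|g_j\|_5\le3N$.

By \eqref{basic} and the smallness of $(M+N)h^{1/2}$, equation \eqref{mild} is solved by the contraction principle. We get $\|w_t\|_5\le Cm_j$, and the integral in \eqref{mild} is bounded by $C(M+N)h^{1/2}m_j$.

At $t=s_{j+1}$, the first term of \eqref{mild} equals $e^{-h_jA}\big((I-P_{1/h_j})w_j+g_j\big)$. We have
\[
\|e^{-h_jA}(I-P_{1/h_j})\|\le e^{-\nu/h_j},\qquad\|e^{-sA}g-g\|_5\le\nu hN^4\|g\|_5\quad(s\le h).
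\]
The restriction on $h$ therefore gives
\[
\|w_{j+1}-g_j\|_5\le h^{1/4}\big(\|w_j\|_5+\|g_j\|_5\big).
\]
Starting from $w_0=0$, induction shows that $\|w_j\|_5\le2\|g\|_5$ throughout, and that
\begin{equation}\label{wj}
\|w_j-g\|_5\le3h^{1/4}\|g\|_5\quad(1\le j\le n),\qquad\|w_{n+i}\|_5\le2h^{i/4}\|g\|_5\quad(i\ge0).
\end{equation}
The bound on $w_j$ uses $u$ only up to time $s_j$. It thus holds whenever step $j$ is active.

On $\mathcal E$ all steps are active. By \eqref{mild} and \eqref{wj}, $\|w_t-g\|_5\le Ch^{1/4}\|g\|_5$ on $[h,\tau]$, and $w_t\to0$ as $t\uparrow s_\infty$. The additional force has no atom at $s_\infty$ and vanishes afterwards. By uniqueness, $w_t=0$ for $t\ge s_\infty$. Since $[0,h]\cup[\tau,s_\infty]$ has length at most $3h$, this proves (G2).

On $\mathcal E$, the fixed point argument and all the above estimates remain valid for complex $g$ with $\|g\|_5<N$. The Picard iterates are polynomial in the data, so $g\mapsto w^g\in L^1(0,2\tau;H^5)$ is holomorphic. The Cauchy estimate for $g\mapsto w^g-\one_{[0,\tau]}g$ gives (G3).

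\medskip\noindent
{\bf Step 4. The change of measure.} We condition on $S$ and $Z$. Let $t(s)=\inf\{t:S_t\ge s\}$. For $s\in(S_{s_j},S_{s_{j+1}}]$ with step $j$ active, put
\[
\eta(s)=\Delta_j^{-1}e^{-(t(s)-s_j)A}v_j ,
\]
and put $\eta(s)=0$ otherwise. The vector $v_j$, and whether step $j$ is active, are determined by $W$ on $[0,S_{s_j}]$. So $\eta$ is adapted to the filtration of $W$. By \eqref{force}, $u^g$ is the solution of \eqref{SNS} with $W$ replaced by $W+\int_0^\cdot\eta\,ds$.

Let $|v|_W^2=\sum_jq_j^{-2}\langle v,e_j\rangle^2$. By (N1) and \eqref{wj},
\[
\int_0^\infty|\eta|_W^2\,ds\le C\sum_{j\text{ active}}h_j^{-2\alpha-2/a}\|g_j-w_j\|_5^2\le h^{-\beta}\|g\|_5^2=\mathfrak c,\qquad\beta=2\alpha+\frac2a+2 .
\]
The Girsanov Theorem gives an exponential density $D$ with $\E D=1$ and $\E[D\,\Phi(u^g)]=\E\Phi(u)$. The last bound implies $\E D^2\le e^{\mathfrak c}$ and $\E D^{-1}\le e^{\mathfrak c}$. Both inequalities in (G4) follow from the Cauchy-Schwarz inequality. This finishes the proof of Proposition \ref{prop-G}.
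\end{proof}

\section{Verification of Claim 1}\label{sec-C1}

We normalise $\|\rho_0\|=1$, so that $\|\nabla\rho_0\|\le\Lambda$. After enlarging $C_0$, it is enough to treat integers $\Lambda$ larger than a constant. We apply Proposition \ref{prop-G} with
\[
M=\Lambda,\qquad N=200\Lambda,\qquad\tau=\Lambda^{-6},\qquad h=\Lambda^{-52}.
\]
By (G1) and \eqref{mom}, $\Pp(\mathcal E^c)\le C/\Lambda$.

\medskip\noindent
{\bf Step 1. A direction which feeds the lowest modes.} We claim that there are
\[
\phi\in\{\sin x_i,\ \cos x_i:1\le i\le d\}\qquad\text{and}\qquad g\in P_NH^5,\quad\|g\|=1,
\]
depending only on $\rho_0$ and $\Lambda$, such that
\begin{equation}\label{dir}
\langle\rho_0,g\cdot\nabla\phi\rangle\ge1/8 .
\end{equation}

Let $\mathbf e_i$ be the coordinate vectors. The Fourier coefficient of $\Pi(\rho_0\nabla e^{\mathrm ix_i})$ at $k+\mathbf e_i\ne0$ has squared modulus
\[
|\hat\rho_0(k)|^2\,\frac{|k|^2-k_i^2}{|k+\mathbf e_i|^2}.
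\]
For each $k\ne0$ there is an $i$ with $k_i^2\le|k|^2/2$, and then this fraction is at least $1/8$. Hence the $2d$ numbers $\|\Pi(\rho_0\nabla\phi)\|^2$ sum to at least $1/8$. So $\|\Pi(\rho_0\nabla\phi)\|\ge1/7$ for one $\phi$.

Since $\|\nabla(\rho_0\nabla\phi)\|\le2\Lambda$, the frequencies above $N$ contribute at most $1/100$. We take for $g$ the normalisation of $P_N\Pi(\rho_0\nabla\phi)$, and \eqref{dir} follows.

\medskip\noindent
{\bf Step 2. A backward solution.} We use the unperturbed velocity $u$ on $[0,\sigma_2]$, and recall that $\sigma_2\le\Cl(\sigma_2)=2R$. Let $\psi^0$ and $\psi$ solve
\begin{align*}
\partial_t\psi^0+u\cdot\nabla\psi^0&=0,&\psi^0_0&=\phi,\\
\partial_t\psi+u\cdot\nabla\psi+\kappa\Delta\psi&=0,&\psi_{\sigma_2}&=\psi^0_{\sigma_2}.
\end{align*}
Then $\|\psi_{\sigma_2}\|=\|\phi\|\le1$, and $\|\psi^0_t\|_{C^3}\le Ce^{C\Cl(t)}$.

The difference $\psi-\psi^0$ solves the backward equation with source $-\kappa\Delta\psi^0$ and zero terminal value. The maximum principle for its gradient gives
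\[
\sup_{t\le\sigma_2}\|\nabla\psi_t-\nabla\psi^0_t\|_{L^\infty}\le C\kappa Re^{CR}=Cc_0\,\kappa\log(e/\kappa)\,(e/\kappa)^{Cc_0},
\]
where $C$ depends only on $d$. We now fix $c_0$ so that the right-hand side is at most $1/32$ for all $\kappa\in(0,1]$.

On $\mathcal E$ we have $\Cl(2\tau)\le4\Lambda\tau$. Thus $2\tau\le\sigma_2$, and $\|\nabla\psi^0_t-\nabla\phi\|_{L^\infty}\le C\Lambda\tau$ for $t\le2\tau$. Therefore, on $\mathcal E$,
\begin{equation}\label{psi}
\sup_{t\le2\tau}\|\nabla\psi_t-\nabla\phi\|_{L^\infty}\le\frac1{16},\qquad I:=\frac1\tau\int_0^\tau\langle\rho_0,g\cdot\nabla\psi_t\rangle\,dt\ge\frac1{16}.
\end{equation}

\medskip\noindent
{\bf Step 3. The pairing is almost affine.} Let $\eps=\Lambda^{-p}$, where the constant $p$ is so large that $h^{-\beta}(\Lambda\eps N^5)^2\le\Lambda^{-2}$. For $m=1,\dots,\Lambda$, let $u^m=u+w^m$ be the process of Proposition \ref{prop-G} associated with $m\eps g$. Let $\rho^m$ solve \eqref{AD} with velocity $u^m$ and initial datum $\rho_0$.

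We work on $\mathcal E$. The two equations give
\[
\frac d{dt}\langle\rho^m_t,\psi_t\rangle=\langle\rho^m_t,w^m_t\cdot\nabla\psi_t\rangle ,
\]
and $w^m$ vanishes after time $2\tau$. Hence
\begin{equation}\label{F}
F_m:=\langle\rho^m_{\sigma_2},\psi_{\sigma_2}\rangle=\langle\rho_0,\psi_0\rangle+\int_0^{2\tau}\langle\rho^m_t,w^m_t\cdot\nabla\psi_t\rangle\,dt .
\end{equation}
The first term on the right depends on the future of $u$, but not on $m$.

For $t\le2\tau$,
\begin{align*}
\frac d{dt}\|\rho^m-\rho_0\|^2&=-2\langle\rho^m-\rho_0,u^m\cdot\nabla\rho_0\rangle-2\kappa\|\nabla\rho^m\|^2+2\kappa\langle\nabla\rho_0,\nabla\rho^m\rangle\\
&\le C\Lambda^2 .
\end{align*}
So $\|\rho^m_t-\rho_0\|\le C\Lambda\tau^{1/2}$. We insert this and (G2) into \eqref{F}, using $\|g\|_5\le N^5$ and \eqref{psi}. The result is
\[
\big|F_m-\langle\rho_0,\psi_0\rangle-m\eps\tau I\big|\le Cm\eps\big(\Lambda\tau^{3/2}+h^{1/4}N^5\big)\le C\eps\tau/\Lambda .
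\]
As $I\ge1/16$, the numbers $F_m$ are at least $\eps\tau/20$ apart. In particular, \emph{at most one $m$ satisfies $|F_m|\le\eps\tau/50$.}

\medskip\noindent
{\bf Step 4. Conclusion.} Let $\Phi$ be the indicator of $\{\|\rho_{\sigma_1}\|\le\eps\tau/50\}$, regarded as a functional of the velocity path. Let $\sigma_1^m$ be the time $\sigma_1$ computed from $u^m$.

On $\mathcal E$, the clocks of $u$ and $u^m$ differ by at most $C\tau\le R$, so $\sigma^m_1\le\sigma_2$. Since $\|\rho^m_t\|$ is nonincreasing,
\[
\|\rho^m_{\sigma^m_1}\|\ge\|\rho^m_{\sigma_2}\|\ge|F_m| .
\]
By Step 3, $\sum_m\Phi(u^m)\le1$ on $\mathcal E$. By (G4) and the choice of $\eps$, $\E\Phi(u)\le\E\Phi(u^m)+2/\Lambda$ for each $m$. Averaging over $m$, we obtain
\[
\Pp\big(\|\rho_{\sigma_1}\|\le\Lambda^{-p-6}/50\big)=\E\Phi(u)\le\frac1\Lambda+\Pp(\mathcal E^c)+\frac2\Lambda\le\frac C\Lambda .
\]
This establishes Claim 1.\qed

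\section{Verification of Claim 2}\label{sec-C2}

We describe a pair of points by $z=(x,r)$, where $r=y-x$ is represented in $[-\pi,\pi]^d$. Put
\[
\bar r=|r|+\sqrt\kappa,\qquad D(z)=\big\{(x',r'):|x'-x|^2+|r'-r|^2/\bar r^2\le\tau^2\big\}.
\]

\subsection{Two auxiliary results}

Let $g^1,\dots,g^{m}$ be the basis vectors $e_j$ with $|k_j|\le3$, and write $g_\xi=\sum_i\xi_ig^i$. Define a linear map $\mathcal L_z:\R^m\times\R^d\to\R^d\times\R^d$ by
\[
\mathcal L_z(\xi,\xi')=\Big(g_\xi(x),\ \frac{g_\xi(y)-g_\xi(x)+2\sqrt{2\kappa}\,\xi'}{\bar r}\Big).
\]

\begin{lemma}\label{lem-onto}
We have $\|\mathcal L_z\|\le C$ and $|\mathcal L_z^*(p,q)|\ge c_2|(p,q)|$, with $c_2>0$ independent of $z$ and $\kappa$.
\end{lemma}

\begin{proof}
The first bound is clear. The variable $\xi'$ contributes $8\kappa|q|^2/\bar r^2$ to $|\mathcal L_z^*(p,q)|^2$. It is therefore enough to prove that, for $r\neq0$,
\begin{equation}\label{onto}
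\sum_i\Big|p\cdot g^i(x)+q\cdot\frac{g^i(y)-g^i(x)}{|r|}\Big|^2\ge c(|p|^2+|q|^2),
\end{equation}
and to apply this with $q|r|/\bar r$ in place of $q$.

The left-hand side is comparable to $\sum_{0<|k|\le3}|\pi_k(p+a_kq)|^2$. Here $\pi_k$ is the projection orthogonal to $k$, and $a_k=(e^{\mathrm ik\cdot r}-1)/|r|$. We add the limits $a_k=\mathrm ik\cdot\theta$, $|\theta|=1$, which arise as $r\to0$. By compactness, it suffices to show that the sum vanishes only for $p=q=0$.

Suppose it vanishes, and let $k$ be of the form $\mathbf e_i$, or $\mathbf e_i+\mathbf e_j$ with $i\ne j$. Note that $a_{2k}\ne a_k$ unless $a_k=0$. Using $k$ and $2k$, we see that $p$ is parallel to $k$, and so is $q$ if $a_k\ne0$. Thus $p=0$. Some $a_{\mathbf e_i}$ is nonzero. For $j\ne i$, one of $a_{\mathbf e_j}$ and $a_{\mathbf e_i+\mathbf e_j}$ is then nonzero too. Hence $q=0$.
\end{proof}

The second lemma is proved in Appendix \ref{app-B}.

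\begin{lemma}\label{lem-P}
For each $\tau\in(0,\frac12]$ there is $C_\tau$ such that, for all $\kappa\in(0,1]$, $F\in\mathcal H$ and $G\in L^2(\T^d\times\T^d)$,
\[
\|F\|^2\le C_\tau\int\!\!\int_{D(z)}|F(z')-G(z)|^2\,\bar r^{-d}\,dz'\,dz .
\]
\end{lemma}

\subsection{The spectral gap}

By \eqref{mom}, there is $M\ge1$, depending on $M_0$, such that $\Pp(\sup_{t\le1}\|u_t\|_5>M)\le1/4$. We then choose, in this order:
\begin{itemize}
\item $\varrho=C_1M$, with $C_1$ a large constant;
\item $N\ge3$ such that $\|g_\xi\|_5\le N/2$ for $|\xi|\le\varrho$;
\item $\tau$ small, with $1/(2\tau)\in\mathbb N$;
\item $h$ small.
\end{itemize}
None of these depends on $\kappa$. We apply Proposition \ref{prop-G} and write $u^\xi=u^{g_\xi}$. By (G1), $\Pp(\mathcal E)\ge1/2$. Let $\pi$ be the uniform distribution on $\{|\xi|\le\varrho\}$, and put
\[
\bar K=\int\mathbf P[u^\xi]\,\pi(d\xi).
\]
Below, $c_3,c_4,C_2$ may depend on $M_0$.

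\medskip\noindent
{\bf Step 1. A minorisation.} We show that on $\mathcal E$ the Markov kernel of $\bar K$ satisfies
\begin{equation}\label{minor}
\bar K(z,dz')\ge c_3\,\bar r^{-d}\,\one_{D(z)}(z')\,dz' .
\end{equation}

Let $\mathcal B=\{\sup_{t\le2\tau}(|b_t|+|b'_t|)\le\tau\}$, an event of positive probability. For $|\xi'|\le\varrho$, the Cameron-Martin density of the shift $b'_t\mapsto b'_t+t\xi'$ is bounded below on $\mathcal B$. So it suffices to fix $(b,b')\in\mathcal B$, and to bound from below the law of the endpoint when $(\xi,\xi')$ is uniformly distributed in the ball of radius $\varrho$.

Let $(\mathsf X,\mathsf Y)$ solve \eqref{2pt}, lifted to $\R^d$, with velocity $u^\xi$ and with $b'_t+t\xi'$ in place of $b'_t$. Put
\[
\Psi(\xi,\xi')=\frac1\tau\Big(\mathsf X_{2\tau}-x,\ \frac{\mathsf Y_{2\tau}-\mathsf X_{2\tau}-r}{\bar r}\Big).
\]
By (G2), $\|u^\xi_t\|_{C^2}\le C\varrho$. For $\varrho\tau\le1$ and $t\le2\tau$, Gronwall's lemma gives
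\begin{equation}\label{disp}
|\mathsf X_t-x|\le C\varrho\tau,\qquad|\mathsf Y_t-\mathsf X_t-r|\le C\varrho\tau\bar r .
\end{equation}
For $(\xi,\xi')=0$ the same holds with $M$ in place of $\varrho$. Thus $|\Psi(0)|\le CM$.

Let $\delta$ denote the derivative in a unit direction $(\delta\xi,\delta\xi')$, and put $\mathsf D=\mathsf Y-\mathsf X$. Then
\begin{align*}
\partial_t\,\delta\mathsf X&=\nabla u^\xi(\mathsf X)\,\delta\mathsf X+\delta u^\xi(\mathsf X),\\
\partial_t\,\delta\mathsf D&=\nabla u^\xi(\mathsf Y)\,\delta\mathsf D+\big(\nabla u^\xi(\mathsf Y)-\nabla u^\xi(\mathsf X)\big)\delta\mathsf X+\delta u^\xi(\mathsf Y)-\delta u^\xi(\mathsf X)+\sqrt{2\kappa}\,\delta\xi' .
\end{align*}
By (G3), $\delta u^\xi$ differs from $\one_{[0,\tau]}g_{\delta\xi}$ by at most $Ch^{1/4}$ in $L^1(0,2\tau;C^1)$. For $h^{1/4}\le\tau$ we first get $|\delta\mathsf X|\le C\tau$ and $|\delta\mathsf D|\le C\tau\bar r$. Using \eqref{disp}, we then obtain
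\[
\|D\Psi-\mathcal L_z\|\le C\big(\varrho\tau+h^{1/4}/\tau\big)\le c_2/2 ,
\]
once $\tau$ and then $h$ are small.

Fix $\eta_1\in\ker\mathcal L_z$ with $|\eta_1|\le1$. Consider $\eta_2\mapsto\Psi(\eta_1+\eta_2)$ on the ball of radius $\varrho-1$ in $(\ker\mathcal L_z)^\perp$. By Lemma \ref{lem-onto}, this map is injective and has Jacobian at most $C$. Its image contains the ball of radius $c_2(\varrho-1)/2$ about $\Psi(\eta_1)$. Since $|\Psi(\eta_1)|\le CM$, the image contains the unit ball if $C_1$ is large.

Integrating over $\eta_1$, we find that the law of $\Psi$ dominates a multiple of Lebesgue measure on the unit ball. This proves \eqref{minor}.

\medskip\noindent
{\bf Step 2. The gap for $\bar K$.} Let $F\in\mathcal H$ and $G=\bar KF$. As $\bar K$ preserves Lebesgue measure,
\[
\|F\|^2-\|G\|^2=\int\!\!\int|F(z')-G(z)|^2\,\bar K(z,dz')\,dz .
\]
By \eqref{minor} and Lemma \ref{lem-P},
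\begin{equation}\label{gap}
\|\bar K\|\le1-c_4\qquad\text{on }\mathcal E .
\end{equation}

\medskip\noindent
{\bf Step 3. The gap for $K$.} Suppose that $\Pp(\|K\|\le1-\eps)<\eps$. Choose a unit vector $F\in\mathcal H$, as a measurable function of $u_{2\tau}$, such that $\|KF\|\ge\|K\|-\eps$. Define two functionals of the velocity path:
\[
\mathcal X(u)=\|\mathbf P[u]F-KF\|^2\in[0,4],\qquad\mathcal Y(u)=1-\|KF\|^2\in[0,1].
\]
Then $\E\mathcal Y(u)\le5\eps$. Since $KF$ is the conditional mean of $\mathbf P[u]F$ given $u_{2\tau}$, we also have $\E\mathcal X(u)\le\E\mathcal Y(u)$. The second inequality in (G4) gives $\E\mathcal X(u^\xi)\le C_2\eps^{1/2}$ for $|\xi|\le\varrho$.

On $\mathcal E$ we have $u^\xi_{2\tau}=u_{2\tau}$, so $F$ and $K$ are the same for all $\xi$. By \eqref{gap}, on $\mathcal E$,
\[
1-c_4\ge\|\bar KF\|\ge1-\mathcal Y(u)-\Big(\int\mathcal X(u^\xi)\,\pi(d\xi)\Big)^{1/2}.
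\]
Taking expectations yields $c_4/2\le5\eps+C_2^{1/2}\eps^{1/4}$. This fails for a sufficiently small $\eps=\eps_0$ depending only on $M_0$. Claim 2 is established.\qed

\appendix

\section{Proof of Lemma \ref{lem-mom}}\label{app-A}

Let $s=1$ if $d=2$, and $s=0$ if $d=3$. Then $B(u,u)$ is orthogonal to $u$ in $H^s$. We also have the standard commutator bound
\[
|\langle B(u,u),u\rangle_{H^5}|\le C\|\nabla u\|_{L^\infty}\|u\|_5^2\le C\|u\|_{d/2+5/4}\|u\|_5^2 .
\]
Interpolate each factor between $H^s$ and $H^{5+\gamma}$. The total power of $\|u\|_{5+\gamma}$ is $37/20$ if $d=2$ and $51/28$ if $d=3$, and both are less than $2$. By Young's inequality, for a large even integer $q$,
\[
|\langle B(u,u),u\rangle_{H^5}|\le\tfrac\nu2\|u\|_{5+\gamma}^2+C(1+\|u\|_s^{q-1}).
\]
Put $\V(u)=1+\|u\|_5^2+\|u\|_s^q$. Along the unforced equation, $\frac d{dt}\V\le-c\V+C$.

Let $p\ge1$ be an integer. The first two derivatives of $\V^p$ on $H^5$ are bounded by $C_p\V^{p-1/q}$, and $\V(u+v)\le C\V(u)\V(v)$. The process $L$ has moments of all orders in $H^5$. By Taylor's formula, the generator of $L$ applied to $\V^p$ is therefore at most $C_p\V^{p-1/q}$. The It\^o formula, justified by Galerkin approximation, shows that
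\[
\V(u_t)^p+\int_0^t\big(c\,\V(u_r)^p-C_p\big)\,dr
\]
is a supermartingale. It follows that
\[
\E\V(u_t)^p\le e^{-ct}\V(u_0)^p+C_p,\qquad\E\sup_{t\le1}\V(u_t)^p\le C_p\V(u_0)^p .
\]
For the second bound, use the maximal inequality with $2p$ in place of $p$. In particular, \eqref{mom} holds.

Finally, let $V_k=\V(u_k)^2$ and $Y_k=\sup_{[k,k+1]}\V(u_t)^2$. Their second moments are bounded in $k$, and
\[
\E[V_{k+1}\mid\mathcal F_k]\le e^{-c}V_k+C,\qquad\E[Y_k\mid\mathcal F_k]\le CV_k .
\]
The strong law for martingales gives first $\limsup n^{-1}\sum_{k\le n}V_k\le C$, and then the same bound for $Y_k$. This implies \eqref{LLN}.\qed

\section{Proof of Lemma \ref{lem-P}}\label{app-B}

Let $J\ge1$ satisfy $2^{-J}<\sqrt\kappa\le2^{1-J}$. We cover $\T^d\times\T^d$ by the sets
\[
A_0=\{|r|>\tfrac14\},\qquad A_j=\{2^{-j-2}<|r|<2^{-j}\}\quad(0<j<J),\qquad A_J=\{|r|<2^{-J}\}.
\]
On $A_j$, $\bar r$ is comparable to $2^{-j}$. The measures of $A_j$ and of $A_j\cap A_{j+1}$ are comparable to $2^{-jd}$. Let $\mathcal D_j$ be the part of the double integral in the lemma where $z\in A_j$, and let $m_j$ be the mean of $F$ over $A_j$.

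After the scaling $r\mapsto2^jr$, each $A_j$ becomes one of three fixed domains. These are connected, because $d\ge2$. Cover each of them by finitely many nonempty open subsets, so small that $U\subset D(z)$ for every $z$ in each resulting set $U\subset A_j$. The mean $F_U$ of $F$ over $U$ minimises the $L^2(U)$ distance to constants. Hence
\[
\int_U|F-F_U|^2\le\frac1{|U|}\int_U\!\int_U|F(z')-G(z)|^2\,dz'\,dz\le C_\tau\mathcal D_j .
\]
Comparing the means along chains of overlapping sets $U$, we get
\[
\int_{A_j}|F-m_j|^2\le C_\tau\mathcal D_j,\qquad\text{and hence}\qquad2^{-jd}|m_{j+1}-m_j|^2\le C_\tau(\mathcal D_j+\mathcal D_{j+1}).
\]

Next,
\[
2^{-jd/2}|m_j-m_0|\le\sum_{i<j}2^{-(j-i)d/2}\,2^{-id/2}|m_{i+1}-m_i| .
\]
Young's convolution inequality gives $\sum_j2^{-jd}|m_j-m_0|^2\le C_\tau\sum_j\mathcal D_j$, with a constant independent of $J$. Since $F$ has mean zero,
\[
\|F\|^2\le\|F-m_0\|^2\le C_\tau\sum_j\mathcal D_j .
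\]
Each point lies in at most three of the sets $A_j$, and the lemma follows.\qed

\begin{thebibliography}{99}
\bibitem{Ba} G. K. Batchelor, Small-scale variation of convected quantities like temperature in turbulent fluid. Part 1, \emph{J. Fluid Mech.} 5 (1959).
\bibitem{BBPS1} J. Bedrossian, A. Blumenthal and S. Punshon-Smith, Almost-sure enhanced dissipation and uniform-in-diffusivity exponential mixing for advection-diffusion by stochastic Navier-Stokes, \emph{Probab. Theory Related Fields} 179 (2021).
\bibitem{BBPS2} J. Bedrossian, A. Blumenthal and S. Punshon-Smith, The Batchelor spectrum of passive scalar turbulence in stochastic fluid mechanics at fixed Reynolds number, \emph{Comm. Pure Appl. Math.} 75 (2022).
\bibitem{BPZ} Z. Brze\'zniak, X. Peng and J. Zhai, Well-posedness and large deviations for 2D stochastic Navier-Stokes equations with jumps, \emph{J. Eur. Math. Soc.} 25 (2023).
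\bibitem{CC} R. Chemnitz and D. Chemnitz, Mixing at the Batchelor scale for white-in-time flows, preprint (2025).
\bibitem{CDG} M. Coti Zelati, T. D. Drivas and R. S. Gvalani, Mixing by statistically self-similar Gaussian random fields, \emph{J. Stat. Phys.} 191 (2024).
\bibitem{DKK} D. Dolgopyat, V. Kaloshin and L. Koralov, Sample path properties of the stochastic flows, \emph{Ann. Probab.} 32 (2004).
\bibitem{GY} B. Gess and I. Yaroslavtsev, Stabilization by transport noise and enhanced dissipation in the Kraichnan model, preprint (2021).
\bibitem{Ha} M. Hairer, Exponential mixing properties of stochastic PDEs through asymptotic coupling, \emph{Probab. Theory Related Fields} 124 (2002).
\bibitem{HPRY} M. Hairer, S. Punshon-Smith, T. Rosati and J. Yi, Lower bounds on the top Lyapunov exponent for linear PDEs driven by the 2D stochastic Navier-Stokes equations, arXiv:2411.10419.
\bibitem{HR} M. Hairer and T. Rosati, Spectral gap for projective processes of linear SPDEs, arXiv:2307.07472.
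\bibitem{KS} S. Kuksin and A. Shirikyan, \emph{Mathematics of Two-Dimensional Turbulence}, Cambridge University Press, 2012.
\bibitem{LLL} Z. Lian, R. Liu and K. Lu, Unique ergodicity for the projective process of the 2D Navier-Stokes equation with nondegenerate noise, arXiv:2608.18075.
\bibitem{Ma} J. C. Mattingly, Exponential convergence for the stochastically forced Navier-Stokes equations and other partially dissipative dynamics, \emph{Comm. Math. Phys.} 230 (2002).
\bibitem{MD} C. J. Miles and C. R. Doering, Diffusion-limited mixing by incompressible flows, \emph{Nonlinearity} 31 (2018).
\bibitem{PZZ} X. Peng, J. Zhai and T. Zhang, Ergodicity for 2D Navier-Stokes equations with a degenerate pure jump noise, arXiv:2405.00414.
\bibitem{Poon} C.-C. Poon, Unique continuation for parabolic equations, \emph{Comm. Partial Differential Equations} 21 (1996).
\bibitem{PR} S. Punshon-Smith and T. Rosati, Unique ergodicity of projective cocycles over the 2D stochastic Navier-Stokes equations, arXiv:2609.01697.
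\bibitem{Ro} K. Rowan, Superexponential dissipation enhancement on $\T^d$, preprint (2025).
\bibitem{Zh} X. Zhang, Derivative formulas and gradient estimates for SDEs driven by $\alpha$-stable processes, \emph{Stochastic Process. Appl.} 123 (2013).
\end{thebibliography}

\end{document}
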